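# Frozen energy and exceptional times in the dynamical random-cluster model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set of times at which an infinite cluster appears in the heat-bath dynamics of the critical random-cluster model on the square lattice. This set has been conjectured to have Hausdorff dimension $1-\xi_1/(2-\xi_4)$, where $\xi_1$ and $\xi_4$ are the one-arm and four-arm exponents, and hence to be non-empty for all cluster weights $q<q_*\approx3.84$. We disprove both statements. The dimension is strictly smaller than predicted for every $q\in(2,q_*)$, and on an interval of weights below $q_*$ there are no exceptional times at all. The proof shows that for $q>2$ the energies of large blocks are frozen over bounded time intervals, whereas a long open arm biases them at a positive proportion of scales.

## 1. Introduction

An event of probability zero can still occur at exceptional times once a random configuration is allowed to evolve. The best understood example is critical dynamical percolation [1]. On the triangular lattice there are times at which an infinite cluster exists [2], and they form a set of Hausdorff dimension $31/36$ [3]; see [4] for a second proof. This value has a simple explanation. The origin is connected to distance $R$ for a fraction $R^{-\xi_1}$ of the time. Such a connection has about $R^{2-\xi_4}$ pivotal sites, and so it lasts for a time $R^{-(2-\xi_4)}$. Counting time intervals of this length suggests the dimension

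$$
1-\frac{\xi_1}{2-\xi_4}. \tag{1.1}
$$

The upper bound is a first moment computation [2], while the lower bound requires sharp noise sensitivity estimates.

The same reasoning can be applied to the heat-bath dynamics of the critical Fortuin–Kasteleyn random-cluster model with cluster weight $q$. The pivotal time scale was observed numerically in [5]. Duminil-Copin, Garban and Pete [6] showed that pivotal edges do not govern the near-critical regime when $q=2$, but reported, on the basis of unpublished work of Garban and Pete, that they do govern the heat-bath dynamics. The associated conjecture, which to the best of our knowledge is due to Garban and Pete, is that (1.1) gives the dimension of the exceptional times whenever it is positive. In particular, exceptional times should exist for all

$$
q<q_*:=4\cos^2(\pi\sqrt{14}/4)\approx3.84 .
$$

We know of no previous upper bound better than the first moment bound (1.1).

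We show here that the conjectured dimension is wrong for every $q\in(2,q_*)$, and that the conjectured threshold is also wrong. The obstruction is the divergence of the specific heat. As Li and Sokal [7] observed, this divergence makes the number of open edges in a large block a slow variable. Over a bounded time interval, these block energies therefore act as a quenched environment. We prove that the one-arm probability is carried by atypical environments, which the dynamics has no time to reach.

A gap between typical and averaged exponents is familiar from the physics of disordered Potts models [8] and of Potts models conditioned on measurements [9]. There too the value $q=2$ is singled out, by the Harris criterion [10]. Our rigorous inputs include the scaling relations of [11] and two recent preprints [12, 13], which identify the scaling limit and the static exponents.

### 1.1. Outline

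Section 2 defines the dynamics and states the results. Section 3 lists the static results that we quote, and derives crossing estimates whose constants do not depend on $q$. Section 4 shows that block energies are frozen by the dynamics and biased by an open arm. The main results are deduced in section 5. Section 6 supplies an upper bound on the four-arm probability whose proof is postponed from section 3.

### 1.2. Notation

Let $\Lambda_r:=[-r,r]^2\cap\mathbb Z^2$, with inner vertex boundary $\partial\Lambda_r$ and edge set $E_r$, and let $\Lambda_r(x):=x+\Lambda_r$. Distances are in the sup norm, and the position of an edge is that of its lower or left endpoint. A circuit in an annulus is always required to surround the hole. Dual paths and circuits cross only closed edges.

We write $f\ll g$ or $g\gg f$ for $f=O(g)$, and $f\asymp g$ if both $f\ll g$ and $g\ll f$. These implied constants, all $o(1)$ terms, and the meaning of "large" may depend on $q$. By contrast, a constant is *absolute* if it depends on nothing, and *uniform* if it depends only on the number $q_0$ in theorem 2.1.

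## 2. Definitions and results

### 2.1. The random-cluster model and its dynamics

Let $q\in[1,4]$. A configuration $\omega$ declares each edge $e$ of $\mathbb Z^2$ open, $\omega(e)=1$, or closed, $\omega(e)=0$. Given a finite edge set $F$ and a configuration $\zeta$, the critical random-cluster measure $\phi_F^\zeta$ is supported on configurations equal to $\zeta$ off $F$, and satisfies

$$
\phi_F^\zeta(\omega)\propto q^{\,o(\omega)/2+k(\omega)} .
$$

Here $o(\omega)$ counts the open edges in $F$, and $k(\omega)$ counts the clusters containing an endpoint of an edge of $F$. These measures satisfy the FKG inequality and are stochastically increasing in $\zeta$. Conditioning on the states of some edges produces a measure of the same form [14].

When $F=E_r$ and $\zeta$ is all closed or all open, we write $\phi_r^0$ or $\phi_r^1$. As $r\to\infty$, both converge to the same self-dual measure $\phi$, which has no infinite cluster [15]. Its conditional law given $\omega=\zeta$ off $F$ is $\phi_F^\zeta$.

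Give each edge an independent rate-one Poisson clock on $\mathbb R$, whose rings carry independent uniform marks in $[0,1]$. When $e$ rings, it becomes open if the mark is at most

$$
\begin{cases}
\sqrt q/(1+\sqrt q), & \text{if the endpoints of $e$ are connected without using $e$},\\
1/(1+\sqrt q), & \text{otherwise},
\end{cases}
$$

and it becomes closed if not.

Applying this rule on $E_n$, with all other edges closed, coupling from the past gives a stationary reversible chain $\omega^n_t$ with marginal $\phi_n^0$. These chains increase with $n$. Their limit $(\omega_t)$ is the *heat-bath dynamics*. It obeys the same update rule, has marginal $\phi$, and is invariant in law under shifts of space and time. Moreover, $\omega_t$ is determined by the rings and marks up to time $t$. The set of *exceptional times* is

$$
\mathcal T:=\{t\ge0:\ \omega_t\text{ has an infinite cluster}\}.
$$

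Let $A_R:=\{0\leftrightarrow\partial\Lambda_R\}$ and $\pi_1(R):=\phi(A_R)$. Let $\pi_4(R)$ be the probability of four arms, alternately open and dual, from a given edge to distance $R$. Let $\pi_4(r,R)$ be the probability of four such arms across $\Lambda_R\setminus\Lambda_r$. With $\kappa:=4\pi/\arccos(-\sqrt q/2)$, set

$$
\xi_1:=\frac{(8-\kappa)(3\kappa-8)}{32\kappa},\qquad
\xi_4:=\frac{(12-\kappa)(4+\kappa)}{8\kappa},\qquad
\iota:=\frac{3\kappa}8-1 .
$$

For $q\in(2,4)$ we have $\xi_1\ge1/8$, $\xi_4<2$ and $\iota\in(1/2,1)$, and $\iota$ decreases with $q$. The prediction (1.1) equals

$$
\frac{7\kappa^2-128}{4(\kappa-4)(\kappa+12)},
$$

which is positive precisely when $q<q_*$.

### 2.2. Results

We write $\dim$ for Hausdorff dimension, with $\dim\emptyset=0$.

**Theorem 2.1.** *Let $q_0\in(2,4)$. There exists $\theta>0$ such that the following hold almost surely, for each $q\in[q_0,4)$.*

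*(i) If $\xi_1+\theta>2-\xi_4$, then $\mathcal T=\emptyset$.*

*(ii) If $\xi_1+\theta\le2-\xi_4$, then*

$$
\dim\mathcal T\le1-\frac{\xi_1+\theta}{2-\xi_4}.
$$

The quantity $2-\xi_4-\xi_1$ is continuous in $q$ and non-positive on $[q_*,4)$. Since $\theta$ does not depend on $q$, both parts of the conjecture fail.

**Corollary 2.2.**

*(i) For every $q\in(2,q_*)$, almost surely $\dim\mathcal T<1-\xi_1/(2-\xi_4)$. In particular, $\dim\mathcal T<13/21$ when $q=3$.*

*(ii) There exists $q_1<q_*$ such that, for every $q\in[q_1,4)$, almost surely $\mathcal T=\emptyset$.*

For dynamical percolation, Hammond, Pete and Schramm [16] showed that the normalised occupation time of $A_R$ converges to a non-trivial local time. They also showed that the configuration at a typical exceptional time is the incipient infinite cluster. Neither statement survives when $q>2$.

**Proposition 2.3.** *Let $q\in(2,4)$.*

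*(i) Almost surely, $\pi_1(R)^{-1}\int_0^1\mathbf 1(\omega_t\in A_R)\,\mathrm dt\to0$ as $R\to\infty$.*

*(ii) There is an event which almost surely contains $\omega_t$ for every $t\ge0$, but which is null for every weak limit point of $\phi(\,\cdot\mid A_R)$.*

Our constant $\theta$ is not explicit. We do not determine the true dimension or the true threshold, and we make no claim about $q\le2$.

## 3. Static estimates

From now on $q\in(2,4)$.

### 3.1. Known results

**(K1) Scaling limit** [12]. As $r\to\infty$, the collection of interface loops under $\phi$, scaled by $1/r$, converges in law to whole-plane nested $\mathrm{CLE}_\kappa$. Two collections are close when their macroscopic loops can be matched so that matched loops are uniformly close on the sphere, up to parametrisation. In a square with one side wired and the others free, the rescaled interface converges as a curve to chordal $\mathrm{SLE}_\kappa$.

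**(K2) Exponents and mixing.** We have $\pi_1(R)=R^{-\xi_1+o(1)}$; see [13, equation (7)]. Theorem 1.1 of [13], which builds on [17], identifies $\iota$ as the exponent of the mixing rate. Combined with [11, theorem 1.6(i) and (v)], it gives two estimates. If $\mathcal C_r$ is the event that $\Lambda_{2r}$ has an open left-right crossing, then

$$
\min_{e\in E_r}\operatorname{cov}_\phi(\omega(e),\mathbf 1_{\mathcal C_r})\ge r^{-\iota-o(1)} . \tag{3.1}
$$

If $R\ge2r$, the event $A$ depends on $E_r$, and the event $B$ depends on edges with both endpoints outside $\Lambda_R$, then

$$
|\phi(A\cap B)-\phi(A)\phi(B)|\ll(r/R)^{1/2}\,\phi(A)\phi(B). \tag{3.2}
$$

**(K3) Arm events** [18, section 6].

(a) We have $\pi_4(r)\pi_4(r,R)\asymp\pi_4(R)\asymp\pi_4(2R)$.

(b) The probability that an open path and a dual path both cross $\Lambda_R\setminus\Lambda_r$ within the upper half-plane is $O(r/R)$.

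(c) Arm separation holds, and we use it in the following standard form. Consider the four sectors of half-angle $\pi/8$ about the coordinate half-axes. With probability $\gg\pi_4(R)$, there are four alternating arms from a horizontal edge at the origin to $\partial\Lambda_{2R}$ which, outside $\Lambda_R$, stay in one sector each. The open arms use the east and west sectors.

**(K4) Universal crossing bounds** [19]. For each $\rho\ge1$ there is an increasing homeomorphism $\psi_\rho$ of $[0,1]$ with the following property. Under any positively associated bond percolation invariant under the symmetries of $\mathbb Z^2$, if a rectangle of aspect ratio $\rho$ is crossed the short way with probability $u$, then it is crossed the long way with probability at least $\psi_\rho(u)$.

**(K5) Double points** [20, theorem 1.1]. The double points of $\mathrm{SLE}_\kappa$ almost surely have Hausdorff dimension $2-\xi_4$.

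The lower bound $\pi_4(R)\ge R^{-\xi_4-o(1)}$ is proved in [13]. We need the matching upper bound, which for $q=2$ is in [21]. We have not found it stated for general $q$, so we prove it in section 6.

**Lemma 3.1.** *As $R\to\infty$ we have $\pi_4(R)\le R^{-\xi_4+o(1)}$.*

### 3.2. Explorations

An *exploration* reveals edges one at a time. The choice of the next edge, and the decision to stop, may depend on the states already seen.

**Lemma 3.2.** *Let $\mu=\phi_F^\zeta$, let $\mathcal F$ be generated by an exploration of $F$, and let $f,g$ be increasing. Then both terms on the right of*

$$
\operatorname{cov}_\mu(f,g)=\mu\big(\operatorname{cov}_\mu(f,g\mid\mathcal F)\big)+\operatorname{cov}_\mu\big(f,\mu(g\mid\mathcal F)\big)
$$

*are non-negative.*

*Proof.* The conditional covariance is non-negative by the FKG inequality. The second term is the expected sum of the products of the increments of the Doob martingales of $f$ and $g$. By monotonicity, both increments are non-negative when the revealed edge is open, and both are non-positive when it is closed. ∎

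We shall repeatedly *condition on a circuit*. The outermost open circuit in an annulus, when it exists, is found by an exploration which reveals exactly the edges on or outside it. The conditional law inside is then the same as if all of those edges were open. Similarly, given the outermost dual circuit, the law inside is the same as if all edges crossing it or outside it were closed. For innermost circuits, inside and outside are exchanged.

### 3.3. Crossing estimates with absolute constants

For fixed $q$, estimates of the following kind are proved in [15]. Corollary 2.2(ii) requires constants which do not depend on $q$.

**Lemma 3.3.**

*(i) There is an absolute integer $K\ge10$ such that, for large $r$, every non-negative function $f$ of the edges in $E_r$ satisfies*

$$
\phi^1_{Kr}(f)\le3\phi^0_{Kr}(f)\ \text{ if $f$ is increasing},\qquad
\phi^0_{Kr}(f)\le3\phi^1_{Kr}(f)\ \text{ if $f$ is decreasing}.
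$$

*(ii) For each $\delta\in(0,1)$ there is $c(\delta)>0$, not depending on $q$, such that the following holds for large $r$. Suppose a rectangle has sides between $\delta r$ and $r/\delta$, and $F$ contains all edges within distance $\delta r$ of it. Then, for every $\zeta$, an open crossing in a given direction has $\phi_F^\zeta$-probability at least $c(\delta)$. The same is true of a dual crossing.*

By the FKG inequality, part (ii) also applies to circuits in annuli made of four such rectangles.

*Proof.* By (K4), self-duality and the FKG inequality, there is an absolute $c_0>0$ with two properties under $\phi$. Every large rectangle of aspect ratio 2 is crossed the long way with probability at least $c_0$. Every large annulus $\Lambda_{2r}\setminus\Lambda_r$ contains an open circuit with probability at least $c_0$.

Let $\ell\ge2$ be an integer. Joining arms by circuits gives

$$
\pi_1(\ell^n)\gg\prod_{j<n}c_0\,\phi(\Lambda_{\ell^j}\leftrightarrow\partial\Lambda_{2\ell^{j+1}}).
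$$

Since $\xi_1\ge1/8$, it follows that

$$
\liminf_{r\to\infty}\phi(\Lambda_r\leftrightarrow\partial\Lambda_{2\ell r})\le c_0^{-1}\ell^{-1/8}.
$$

Fix an absolute $\ell$ making the right side less than $1/10$. By self-duality, along a sequence of radii $r\to\infty$ the annulus $\Lambda_{3\ell r}\setminus\Lambda_{r/2}$ contains both an open and a dual circuit with probability at least $4/5$. An interface loop surrounding the origin then lies between them.

The existence of the limit in (K1) transfers this statement to all large radii, at the price of a wider annulus. Thus, for every large $r$, the annulus $\Lambda_{32\ell r}\setminus\Lambda_{2r}$ contains a loop surrounding the origin with probability at least $2/3$. Such a loop has an open circuit on one side and a dual circuit on the other, and duality exchanges the two orders. Put $K:=33\ell$. Each order then occurs in $\Lambda_{Kr}\setminus\Lambda_r$ with probability at least $1/3$.

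Take the order with the dual circuit outside, and condition on the outermost dual circuit. By monotonicity, $\Lambda_{Kr}\setminus\Lambda_r$ contains an open circuit with $\phi^0_{Kr}$-probability at least $1/3$. Conditioning $\phi^0_{Kr}$ on the outermost open circuit now gives $\phi^0_{Kr}(f)\ge\phi^1_{Kr}(f)/3$ for increasing $f\ge0$. The other order gives the statement for decreasing $f$. This proves (i).

For (ii), let $s$ be an even integer close to $\delta r/(10K)$. The required crossing is implied by long-way crossings of a chain of $2s\times s$ and $s\times 2s$ rectangles along the midline. Their number is bounded in terms of $\delta$. Each lies in a box $\Lambda_s(x)$ such that $F$ contains the edges of $\Lambda_{Ks}(x)$. By (i) and monotonicity, each is crossed with probability at least $c_0/3$, and the FKG inequality completes the proof. The dual case is identical. ∎

## 4. Block energies

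Fix $q_0\in(2,4)$, let $q\in[q_0,4)$, and put $y:=1-\iota(q_0)>0$.

### 4.1. Slow observables

The following is a maximal version of the Li–Sokal estimate [7]. It is obtained from the forward-backward martingale decomposition of Lyons and Zheng [22].

**Lemma 4.1.** *Let $N$ count the open edges in a finite set $B$. Then*

$$
\mathbb E\sup_{t\in[0,1]}|N(\omega_t)-N(\omega_0)|^2\le9|B|.
$$

*Proof.* First consider the finite chain $\omega^n$, with generator $\mathcal L$, and the martingale

$$
M_t:=N(\omega^n_t)-N(\omega^n_0)-\int_0^t\mathcal LN(\omega^n_s)\,\mathrm ds .
$$

Its jumps have size one and occur only at rings in $B$, so $\mathbb EM_1^2\le|B|$. Define $\hat M$ in the same way from the chain reversed on $[0,1]$, which has the same law. Except at jump times,

$$
2\big(N(\omega_t^n)-N(\omega_0^n)\big)=M_t-\hat M_1+\hat M_{1-t}.
$$

Doob's inequality bounds the $L^2$ norm of the supremum of the right side by $5|B|^{1/2}$. This proves the claim for $\omega^n$.

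The set $B$ has finitely many rings in $[0,1]$. Hence $\omega^n$ and $\omega$ agree on $B\times[0,1]$ for all large $n$, and Fatou's lemma applies. ∎

We next construct observables which are slow, but which still respond to boundary conditions.

**Lemma 4.2.** *There are a uniform integer $m\ge2$, a uniform $\beta>0$, and increasing functions $Z_r$ with values in $[0,1]$, such that:*

*(i) $Z_r$ depends only on the edges of $[2r,3r]\times[0,r]$;*

*(ii) for large $r$,*

$$
\mathbb E\sup_{t\in[0,1]}|Z_r(\omega_t)-Z_r(\omega_0)|^2\le r^{-y};
$$

*(iii) for large $k$, at least $yk/2$ of the scales $r\in\{1,m,\dots,m^{k-1}\}$ satisfy*

$$
\phi^1_{8r}(Z_r)-\phi^0_{8r}(Z_r)\ge\beta. \tag{4.1}
$$

*Proof.* Let $B_r$ be the block of $2r^2$ edges with positions in $[0,r)^2$, and let $N_r$ count its open edges. Set

$$
V(r):=\operatorname{var}_\phi(N_r),\qquad D(r):=\phi^1_{Kr}(N_r)-\phi^0_{Kr}(N_r).
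$$

Summing (3.1) over $B_r$ and applying the Cauchy–Schwarz inequality gives

$$
V(r)\ge r^{4-2\iota-o(1)}\ge r^{2+2y-o(1)}. \tag{4.2}
$$

Choose $m$ with $m^y\ge(2K+3)^2+1$. Call $r$ *good* if $D(r)\ge m^{-2}V(r)^{1/2}$.

The block $B_{mr}$ is a disjoint union of $m^2$ translates $rx+B_r$. The edge counts of any two translates have covariance at most $V(r)$. If $\|x-x'\|\ge K+2$, then $rx'+B_r$ lies outside $\Lambda_{Kr}(rx)$. Conditioning on it therefore moves the mean count in $rx+B_r$ by at most $D(r)$, and the covariance is at most $D(r)V(r)^{1/2}$. Consequently

$$
V(mr)\le m^2(2K+3)^2V(r)+m^4D(r)V(r)^{1/2}.
$$

If $r$ is not good, this gives $V(mr)\le m^{2+y}V(r)$. For every $r$ we have $V(mr)\le m^4V(r)$. So if $g_k$ of the scales $1,m,\dots,m^{k-1}$ are good, then

$$
V(m^k)\le V(1)\,m^{(2+y)k+(2-y)g_k}.
$$

Comparison with (4.2) yields

$$
\liminf_{k\to\infty}\frac{g_k}{k}\ge\frac{y}{2-y}>\frac y2. \tag{4.3}
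$$

Let $Y:=(N_r-\phi(N_r))/V(r)^{1/2}$ and $b:=2m^2$, and let $\bar Y$ be $Y$ truncated to $[-b,b]$. Then $Y=\bar Y+(Y-b)_+-(-Y-b)_+$. For large $r$, lemma 3.3(i) and the inequality $(u-b)_+\le u^2/(4b)$ give

$$
\phi^1_{Kr}\big((Y-b)_+\big)+\phi^0_{Kr}\big((-Y-b)_+\big)\le3\phi\big((|Y|-b)_+\big)\le\frac3{4b}\le\frac1{2m^2}.
$$

Hence $\phi^1_{Kr}(\bar Y)-\phi^0_{Kr}(\bar Y)\ge1/(2m^2)$ at every large good scale.

Define $Z_r$ to be the translate of $(\bar Y+b)/(2b)$ by $x=(2r,0)$. Part (i) is clear, and part (ii) follows from lemma 4.1 and (4.2). Since $\Lambda_{8r}\subset\Lambda_{Kr}(x)$, monotonicity shows that (4.1) holds at every large good scale, with $\beta:=1/(8m^4)$. Part (iii) now follows from (4.3). ∎

### 4.2. The bias produced by an arm

The next lemma converts a response to boundary conditions into a response to an arm. Comparisons of this type between boundary influence and covariances were developed in [11]. We give a direct argument which keeps track of the constants.

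**Lemma 4.3.** *There are uniform constants $L\ge10$ and $\epsilon>0$ with the following property. Let $r$ be large and satisfy (4.1), let $F:=E_{Lr}\setminus E_{r/L}$, and let $R\ge Lr$. Then, for every $\zeta$ with $\phi_F^\zeta(A_R)>0$,*

$$
\phi_F^\zeta(Z_r\mid A_R)\ge\phi(Z_r)+\epsilon .
$$

*Proof.* Abbreviate $\mu:=\phi_F^\zeta$, $Z:=Z_r$ and $A:=A_R$. Put $O_s:=\{\Lambda_s\leftrightarrow\partial\Lambda_R\}$. Let $\mu^1$ and $\mu^0$ be the measures on $E_{8r}\setminus E_{r/L}$ which have $\zeta$ on $E_{r/L}$ and have all edges off $E_{8r}$ open or closed, respectively. Below, $c$ denotes a positive absolute constant which may change from line to line.

*Step 1: the effect of $\zeta$ is small.* We claim that

$$
|\mu(Z)-\phi(Z)|\le\eta(L),\qquad |\mu^i(Z)-\phi^i_{8r}(Z)|\le\eta(L)\quad(i=0,1), \tag{4.4}
$$

where $\eta$ is an absolute function tending to zero as $L\to\infty$.

Fix the outer boundary condition. Let $\nu^+$ and $\nu^-$ be the measures with $E_{r/L}$ all open and all closed. Apply lemma 3.3(ii) in a number of disjoint annuli proportional to $\log L$. This shows that, under $\nu^+$, there is a dual circuit in $\Lambda_r\setminus\Lambda_{r/L}$ except with probability at most $\eta(L)/2$, for a suitable $\eta$. Given the innermost such circuit, the law outside it is dominated by $\nu^-$. Thus $\nu^+(Z)-\nu^-(Z)\le\eta(L)/2$.

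By monotonicity, any change to the inner boundary condition therefore moves the mean of $Z$ by at most $\eta(L)/2$. The same holds for a change outside $E_{Lr}$, using the outermost dual circuit in $\Lambda_{Lr}\setminus\Lambda_{3r}$. Since $\phi$ and $\phi^i_{8r}$ are mixtures over these boundary conditions, (4.4) follows. We take $L$ large enough that $\eta(L)\le\beta/4$.

*Step 2: $Z$ is correlated with an arm that stops short of it.* We claim that, for an absolute $c_1>0$,

$$
\operatorname{cov}_\mu(Z,\mathbf 1_{O_s})\ge c_1\beta\,\mu(O_{5r})\qquad\text{for all }s\in[4r,5r]. \tag{4.5}
$$

Let $\mathcal F$ be generated by the exploration of the outermost open circuit $\gamma$ in $\Lambda_{8r}\setminus\Lambda_{7r}$. Let $H\in\mathcal F$ be the event that $\gamma$ exists and is connected to $\partial\Lambda_R$. The FKG inequality and lemma 3.3(ii) give $\mu(H)\ge c\mu(O_{5r})$.

On $H$, write $\nu:=\mu(\,\cdot\mid\mathcal F)$. The event $O_s$ now fails exactly when a dual circuit separates $\Lambda_s$ from $\gamma$. Lemma 3.3(ii), applied in $\Lambda_{6r}\setminus\Lambda_{5r}$, gives $\nu(O_s^c)\ge c$. Since $\gamma$ is open, $\nu(Z)\ge\mu^1(Z)$. Conditioning on the outermost separating dual circuit gives $\nu(Z\mid O_s^c)\le\mu^0(Z)$. By (4.1) and (4.4), on $H$ we therefore have

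$$
\operatorname{cov}_\nu(Z,\mathbf 1_{O_s})=\nu(O_s^c)\,\big[\nu(Z)-\nu(Z\mid O_s^c)\big]\ge c\beta/2 .
$$

Off $H$ the conditional covariance is non-negative, so lemma 3.2 yields (4.5).

*Step 3: extending the arm to the origin.* Put $k:=\lceil4/(c_1\beta)\rceil$ and $w:=\lfloor r/k\rfloor$. The events $O_s$ increase with $s$. We can therefore fix $s\in\{4r+w,4r+2w,\dots,4r+kw\}$ such that

$$
\mu(O_s\setminus O_{s-w})\le\mu(O_{5r})/k. \tag{4.6}
$$

Let $\mathcal G$ be generated by the edges off $E_s$, so that $O_s\in\mathcal G$. Set $h:=\mu(A\mid\mathcal G)$. This function is increasing and vanishes off $O_s$.

Let $a$ be the probability of $A_{2r}$ when $\zeta$ is imposed on $E_{r/L}$ and all edges off $E_{3r}$ are open. Monotonicity gives $\mu(A_{2r}\mid\mathcal G)\le a$, and so

$$
0<\mu(A)\le\mu(A_{2r}\cap O_s)\le a\,\mu(O_{5r}). \tag{4.7}
$$

Conversely, conditioning on the outermost open circuit in $\Lambda_{3r}\setminus\Lambda_{2r}$ gives $\mu(A_{2r}\mid\mathcal G)\ge ca$.

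The events $A_{2r}$ and $O_{s-w}$ imply $A$ in the presence of three connectors:

- an open circuit in $\Lambda_{2r}\setminus\Lambda_r$;
- an open circuit in $\Lambda_{s-w/2}\setminus\Lambda_{s-w}$;
- an open horizontal crossing of $[r,s-w/2]\times[0,r]$.

Lemma 3.3(ii) applies to each connector under $\mu(\,\cdot\mid\mathcal G)$. The FKG inequality then gives

$$
h\ge c_2\,a\,\mu(O_{s-w}\mid\mathcal G), \tag{4.8}
$$

where $c_2>0$ depends only on $k$.

Let $\lambda:=c_2a/2$ and $W:=O_s\cap\{h<\lambda\}$. On $W$, equation (4.8) implies $\mu(O_s\setminus O_{s-w}\mid\mathcal G)\ge1/2$. It follows from (4.6) that

$$
\mu(W)\le2\mu(O_{5r})/k\le c_1\beta\,\mu(O_{5r})/2. \tag{4.9}
$$

Now $(h-\lambda)_+$ is increasing, and $0\le\lambda\mathbf 1_{O_s}-\min(h,\lambda)\le\lambda\mathbf 1_W$. Using in turn lemma 3.2, the FKG inequality, and $0\le Z\le1$, we obtain

$$
\begin{aligned}
\operatorname{cov}_\mu(Z,\mathbf 1_A)&\ge\operatorname{cov}_\mu(Z,h)\\
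&\ge\operatorname{cov}_\mu(Z,\min(h,\lambda))\\
&\ge\lambda\big[\operatorname{cov}_\mu(Z,\mathbf 1_{O_s})-\mu(W)\big].
\end{aligned}
$$

By (4.5), (4.9) and (4.7), the last line is at least $c_1c_2\beta\,\mu(A)/4$. Thus $\mu(Z\mid A)\ge\mu(Z)+2\epsilon$, with $\epsilon:=c_1c_2\beta/8$.

This $\epsilon$ does not depend on $L$. We may therefore also require $\eta(L)\le\epsilon$, and the lemma follows from (4.4). ∎

### 4.3. Combining the scales

Choose a uniform integer $j_0$ with $m^{j_0}\ge L^2$. List the powers of $m$ which satisfy (4.1) and are large enough for lemma 4.3, and retain every $j_0$th one. This gives scales $r_1<r_2<\cdots$ with $r_{j+1}\ge L^2r_j$. By lemma 4.2(iii), for large $R$,

$$
n(R):=\#\{j:Lr_j\le R\}\ge\chi\log R,\qquad\text{where }\chi:=\frac{y}{3j_0\log m}.
$$

Define

$$
S_n:=\sum_{j\le n}\big(Z_{r_j}-\phi(Z_{r_j})\big),\qquad
G_R:=\{S_{n(R)}\le\epsilon\, n(R)/2\},\qquad
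\theta:=\chi\epsilon^2/8 .
$$

The event $G_R$ depends only on $E_R$, and $\theta$ is uniform.

**Proposition 4.4.**

*(i) Almost surely, $\sup_{t\in[0,1]}|S_n(\omega_t)|/n\to0$.*

*(ii) For $n\le n(R)$, we have $\phi(S_n\le\epsilon n/2\mid A_R)\le e^{-\epsilon^2n/8}$. In particular, for large $R$,*

$$
\phi(A_R\cap G_R)\le\pi_1(R)\,R^{-\theta}. \tag{4.10}
$$

*Proof.* By (3.2), the covariance of $Z_{r_i}$ and $Z_{r_j}$ decays exponentially in $|i-j|$. Hence $\operatorname{var}_\phi(S_n)\ll n$. Chebyshev's inequality and the Borel–Cantelli lemma give $S_n(\omega_0)/n\to0$ along the squares. Since the increments of $S_n$ are bounded, the full sequence converges too.

Lemma 4.2(ii) shows that $\sum_j\sup_{t\in[0,1]}|Z_{r_j}(\omega_t)-Z_{r_j}(\omega_0)|$ has finite expectation. Part (i) follows.

For (ii), note that $Z_{r_1},\dots,Z_{r_{j-1}}$ depend only on $E_{r_j/L}$. Apply lemma 4.3 after conditioning on the edges off $E_{Lr_j}\setminus E_{r_j/L}$. Under $\phi(\,\cdot\mid A_R)$, the $j$th increment of $S$ then has conditional mean at least $\epsilon$ given the earlier ones, for each $j\le n(R)$. It differs from that conditional mean by at most one. The Azuma–Hoeffding inequality gives the claim. ∎

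## 5. Exceptional times

Put $d:=2-\xi_4>0$. Fix a large $R_0$, and let $G:=\bigcap_{R\ge R_0}G_R$. Let $\Omega$ be the event that $\omega_t\in G$ for all $t\in[0,1]$. By proposition 4.4(i), $\mathbb P(\Omega)\to1$ as $R_0\to\infty$. It therefore suffices to prove almost sure statements on $\Omega$, and implied constants may now depend on $R_0$.

We follow the first moment argument of [2], restricted to $G$. Let $P_e$ be the event that the edge $e$ is pivotal for $A_R$.

**Lemma 5.1.** *As $R\to\infty$,*

$$
\sum_{e\in E_R}\phi(P_e\cap G)\le R^{-\xi_1+(d-\theta)_++o(1)}.
$$

*Proof.* On $P_e$, one endpoint of $e$ is connected to $0$ and the other to $\partial\Lambda_R$. Moreover, closing $e$ leaves a dual circuit in $\Lambda_R$ which crosses $e$ and surrounds $0$.

Let $u$ be the distance from $e$ to the origin. The edges with $u<8R_0$ contribute $O(\pi_1(R))$ in total, since a pivotal edge is open with conditional probability at least $1/3$.

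Suppose next that $8R_0\le u\le R/2$. Then $P_e\cap G$ implies:

- the event $A_{u/8}\cap G_{u/8}$;
- four arms from $e$ to distance $u/8$;
- the event $\Lambda_{4u}\leftrightarrow\partial\Lambda_R$, taken to be certain if $4u\ge R$.

By (3.2), the probability of all three is at most a constant times the product of their probabilities. Lemma 3.3(ii) and the FKG inequality give

$$
\pi_1(u/8)\,\phi(\Lambda_{4u}\leftrightarrow\partial\Lambda_R)\ll\pi_1(R).
$$

Hence, by (4.10) and lemma 3.1,

$$
\phi(P_e\cap G)\ll\pi_1(R)\,u^{-\theta-\xi_4+o(1)}.
$$

There are $O(u)$ edges for each $u$, so these edges contribute at most $\pi_1(R)R^{(d-\theta)_++o(1)}$.

Finally, suppose that $u>R/2$. Let $s:=R-u+1$, and let $z$ be a point of $\partial\Lambda_R$ nearest to $e$. The box $\Lambda_R$ lies in a half-plane whose boundary contains $z$. The event $P_e\cap G$ now implies:

- the event $A_{R/8}\cap G_{R/8}$;
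- four arms from $e$ to distance $s/8$;
- an open path and a dual path crossing $\Lambda_{R/8}(z)\setminus\Lambda_{4s}(z)$ within that half-plane.

A condition is omitted when its annulus is empty. By (3.2), (4.10), (K3)(b) and lemma 3.1,

$$
\phi(P_e\cap G)\ll\pi_1(R)\,R^{-\theta}\,s^{-\xi_4+o(1)}\,\frac sR .
$$

There are $O(R)$ edges for each $s$, so these edges contribute at most $\pi_1(R)R^{d-\theta+o(1)}$. Adding the three contributions proves the lemma. ∎

*Proof of theorem 2.1.* By invariance under shifts of space and time, and countable stability of Hausdorff dimension, it suffices to consider

$$
\mathcal T_0:=\{t\in[0,1]:\ 0\leftrightarrow\infty\text{ in }\omega_t\}.
$$

For every $R$, this set is contained in $U_R:=\{t\in[0,1]:\omega_t\in A_R\}$, which is a finite union of intervals. Let $J_R$ be the number of its components, and $|U_R|$ its length. Fubini's theorem and (4.10) give

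$$
\mathbb E(|U_R|\,\mathbf 1_\Omega)\le\phi(A_R\cap G)\le\pi_1(R)R^{-\theta}. \tag{5.1}
$$

A component of $U_R$ begins either at time $0$, or at a ring $t$ of an edge $e$ with $\omega_{t-}\in P_e$. On $\Omega$ we also have $\omega_{t-}\in G$, since $G$ is an intersection of events depending on finitely many edges. The process $\omega_{t-}$ is predictable and the clocks have rate one. Lemma 5.1 therefore gives

$$
\mathbb E(J_R\mathbf 1_\Omega)\le\phi(A_R\cap G)+\sum_{e\in E_R}\phi(P_e\cap G)\le R^{-\xi_1+(d-\theta)_++o(1)}. \tag{5.2}
$$

If $\xi_1+\theta>d$, the right side tends to zero. Since $\mathcal T_0\ne\emptyset$ implies $J_R\ge1$ for every $R$, part (i) follows.

Suppose instead that $\xi_1+\theta\le d$. The set $U_R$ can be covered by at most $J_R+R^d|U_R|$ intervals of length $R^{-d}$. By (5.1) and (5.2), for every $\alpha>1-(\xi_1+\theta)/d$,

$$
\mathbb E\big[(J_R+R^d|U_R|)\,R^{-d\alpha}\,\mathbf 1_\Omega\big]\le R^{d-\xi_1-\theta-d\alpha+o(1)}\to0 .
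$$

By Fatou's lemma, the $\alpha$-dimensional Hausdorff measure of $\mathcal T_0$ vanishes almost surely on $\Omega$. This proves part (ii). ∎

*Proof of proposition 2.3.* Take $q_0=q$. By (5.1), the sum of $|U_R|/\pi_1(R)$ over dyadic $R$ is almost surely finite on $\Omega$. Since $U_R$ decreases with $R$ and $\pi_1(2R)\asymp\pi_1(R)$, part (i) follows.

For part (ii), consider the event $\{S_n/n\to0\}$. By proposition 4.4(i) and stationarity, it almost surely holds at all times. Each $S_n$ depends on finitely many edges, so proposition 4.4(ii) passes to any weak limit point of $\phi(\,\cdot\mid A_R)$. By the Borel–Cantelli lemma, $\liminf S_n/n\ge\epsilon/2$ almost surely under such a limit. ∎

## 6. Proof of the four-arm bound

It remains to prove lemma 3.1. We use a standard second moment argument: a larger four-arm probability would give the limiting interface too many double points.

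*Proof of lemma 3.1.* Suppose that $R^\xi\pi_4(R)$ is unbounded for some $\xi\in(0,\xi_4)$. We restrict attention to the infinite sequence of radii $R$ at which it attains a new maximum. Along this sequence,

$$
\pi_4(r)\le(R/r)^\xi\,\pi_4(R)\qquad\text{for all integers }1\le r\le R. \tag{6.1}
$$

Let $\mu$ be the random-cluster measure on $\Lambda_{bR}$ which is wired on the right side and free on the other three. It arises from $\phi$ by conditioning on finitely many edges off $E_{bR}$. By (3.2), we may fix an integer $b\ge10$ so large that, on $E_{4R}$, the density of $\mu$ with respect to $\phi$ lies in $[1/2,3/2]$.

For a horizontal edge $e\in E_R$, let $Q_e$ be the event that:

- $e$ is open and has four alternating arms to distance $2R$;
- one open arm is connected to the right side without using $e$;
- the two dual arms are dual-connected to the top and to the bottom, respectively.

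We claim that

$$
\mu(Q_e)\gg\pi_4(R). \tag{6.2}
$$

Centre the coordinates at $e$, and start from the event in (K3)(c), which has $\mu$-probability $\gg\pi_4(R)$. Widen the four sectors to half-angle $\pi/5$, and remove $\Lambda_R$ from each. The resulting regions are disjoint.

Conditionally on all edges outside the eastern region, our event is increasing. We intersect it with an open vertical crossing of $[1.3R,1.7R]\times[-0.75R,0.75R]$, and an open horizontal crossing of the strip $|x_2|\le R/2$ from $x_1=1.3R$ to the right side. These crossings join the eastern arm to that side. The wired boundary condition there is favourable, so by monotonicity it may be moved away before lemma 3.3(ii) is applied. The FKG inequality shows that the cost is a constant factor.

We then treat the northern and southern regions in the same way, with dual paths. Requiring $e$ to be open costs one more constant factor. This proves (6.2).

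Now let $e,f\in E_R$ be horizontal edges, and let $\rho$ be one plus their distance. On $Q_e\cap Q_f$, each edge has four arms to distance $\rho/8$. There are also four arms around $e$ from distance $2\rho$ to distance $2R$, if $\rho<R$. By (3.2), (K3)(a) and (6.1),

$$
\mu(Q_e\cap Q_f)\ll\pi_4(\rho)\,\pi_4(R)\ll(R/\rho)^\xi\,\pi_4(R)^2. \tag{6.3}
$$

Define a random measure $\sigma_R$ as follows. For each $e$ such that $Q_e$ occurs, spread mass $1/(R^2\pi_4(R))$ uniformly over the square of side $1/R$ centred at $e/R$. By (6.2), the expected total mass is bounded below. By (6.3), for each $\alpha\in[0,2-\xi)$ the expectation of the energy

$$
\iint|z-z'|^{-\alpha}\,\sigma_R(\mathrm dz)\,\sigma_R(\mathrm dz')
$$

is bounded above. The case $\alpha=0$ bounds the second moment of the mass.

Fix $\alpha\in(2-\xi_4,2-\xi)$. The Paley–Zygmund and Markov inequalities give $c>0$ such that, with probability at least $c$, the mass is at least $c$ and the energy is at most $1/c$.

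By (K1), tightness and the Skorokhod representation theorem, we may pass to a subsequence along which two limits hold almost surely. The measure $\sigma_R$ converges weakly to some $\sigma$, and the rescaled interface converges uniformly, after reparametrisation, to an $\mathrm{SLE}_\kappa$ curve. The energy is lower semicontinuous. So with positive probability $\sigma$ is non-zero and has finite energy, and its support then has dimension at least $\alpha$.

On $Q_e$, the edge $e$ belongs to the cluster of the wired side, and both adjacent faces are dual-connected to the free boundary. The interface therefore passes along both sides of $e$. Between these passages it goes around the second open arm, and so traces a path of diameter at least $R$. It follows that every point in the support of $\sigma$ is a double point of the limiting curve. Since $\alpha>2-\xi_4$, this contradicts (K5). ∎
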